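\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[margin=2.5cm, centering]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1 \rangle}
\newcommand{\ud}{{\: \rm d}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{main_theorem}{Theorem}
\renewcommand{\themain_theorem}{\Alph{main_theorem}}
\numberwithin{equation}{section}

\title[Stability without smallness]
{Stability of Wannier--Stark ladders and periodically driven quantum systems without smallness assumptions}
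\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study quantum systems under a constant or time-periodic force of arbitrary strength. We show that the $\delta'$ Wannier--Stark ladder has dense pure point spectrum for every coupling constant and every field outside a set of Hausdorff dimension zero. We next consider time-periodic Schr\"odinger equations. For frequencies outside such a set, we prove that subpolynomial growth of Sobolev norms forces the Floquet spectrum to be pure point and smooth solutions to be bounded. This gives stability for every smooth potential on a torus or a sphere of any dimension. Finally, we obtain the same conclusion for the harmonic oscillator driven by a decaying potential.
\end{abstract}

\maketitle

\section{Introduction}
Let $H_0 \geq 1$ be a self-adjoint operator with discrete spectrum on a Hilbert space $\calH$. We assume that for some $C > 0$,
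\begin{equation}
	\label{eq:count}
	\dim \operatorname{ran} \ind(H_0 \leq \lambda) \leq C \lambda^C, \qquad \lambda \geq 1.
\end{equation}
For $s \geq 0$, let $\calH^s$ be the domain of $H_0^s$, with the norm $\|u\|_s = \|H_0^s u\|$. Let $V$ be a function on $\TT = \RR/2\pi\ZZ$ whose values are bounded self-adjoint operators, such that
\begin{equation}
	\label{eq:V}
	V \in C^\infty\big(\TT; \mathcal{L}(\calH^s)\big) \quad\text{for every } s \geq 0.
\end{equation}
Given a \emph{frequency} $\omega > 0$, we denote by $U(t,t')$ the propagator of
\begin{equation}
	\label{eq:schr}
	i \partial_t u = \big(H_0 + V(\omega t)\big) u,
\end{equation}
and by $M = U(T, 0)$, $T = 2\pi/\omega$, the \emph{monodromy operator}. We say that $\omega$ is \emph{stable} if
\begin{enumerate}
	\item[(a)] $\calH$ has an orthonormal basis of eigenvectors of $M$ which lie in $\bigcap_s \calH^s$;
	\item[(b)] for all $s \geq 0$ and $\epsilon > 0$ there is $C > 0$ such that $\sup_{t \in \RR} \|U(t,0) u\|_s \leq C \|u\|_{s+\epsilon}$.
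\end{enumerate}
At a stable frequency every solution is almost periodic, and a smooth state never absorbs an unbounded amount of energy. The question of when this happens is the quantum stability problem. It goes back to Enss and Veseli\'c \cite{EV}, whose model case was the driven harmonic oscillator, and to Bellissard \cite{Bel}, who considered the pulsed rotor.

Stability has been proved by KAM methods, see \cite{Bel, Com, DS, BG}. For tori this was done in \cite{EK}, and for the harmonic oscillator with a decaying potential in \cite{Wang1, GT, GP}. Several of these works allow quasi-periodic forcing. All of them are perturbative: $V$ has to be small, and a set of frequencies of small positive measure is discarded.

Much less is known when $V$ is large. If the gaps of $H_0$ grow, then $M$ has no absolutely continuous spectrum \cite{How2}. To get pure point spectrum, however, \cite{How2} adds a random perturbation to the eigenvalues. On tori, Bourgain \cite{Bou1} proved the subpolynomial bound
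\begin{equation}
	\label{eq:sub}
	\|U(t,0) u\|_s \leq C_{s,\epsilon} (1+|t|)^\epsilon \|u\|_s, \qquad t \in \RR,\ s \geq 0,\ \epsilon > 0.
\end{equation}
Bounds of this type are now known for many other systems \cite{Nen, Del, MR, BM, BGMR}. They can be made logarithmic for analytic potentials on the circle \cite{Wang2}, and unbounded orbits do occur \cite{Bou2}. To our knowledge it has remained open whether a fixed large potential is stable at almost every frequency, even for the rotor
\begin{equation}
	\label{eq:rotor}
	i\partial_t u = -\partial_x^2 u + \lambda \cos(\omega t) \cos(x) u, \qquad x \in \TT.
\end{equation}

The problem has a well-known stationary counterpart. For $F > 0$ and $\beta \in \RR\setminus\{0\}$, the \emph{$\delta'$ Wannier--Stark ladder} is the operator $H_F$ in $L^2(\RR)$ which acts as $-\psi'' - Fx\psi$ on $\RR \setminus \ZZ$, subject to
\begin{equation}
	\label{eq:jump}
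	\psi'(n+) = \psi'(n-) =: \psi'(n), \qquad \psi(n+) - \psi(n-) = \beta \psi'(n), \qquad n \in \ZZ.
\end{equation}
Avron, Exner and Last \cite{AEL} showed that $H_F$ has no absolutely continuous spectrum (see also \cite{Ex1}), and left open whether the spectrum is pure point. Asch, Duclos and Exner \cite{ADE} proved that it is for resonant fields and, by a KAM scheme, for non-resonant fields in a perturbative regime. The comb of $\delta$ interactions, whose gaps do not grow, behaves differently \cite{FL}. Our first result answers the question for every $\beta$ and almost every $F$.

\begin{main_theorem}
	\label{thm:A}
	Let $\beta \neq 0$. There is a set $\calZ \subset (0,\infty)$ of Hausdorff dimension zero such that for $F \notin \calZ$ the operator $H_F$ has pure point spectrum, its eigenvalues are dense in $\RR$, and each eigenfunction satisfies
	\begin{equation}
		\label{eq:decay}
		|\psi(x)| \leq C e^{-c x \log x}, \qquad x \geq 2,
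	\end{equation}
	for some $c, C > 0$. On the other hand, for $F$ in a dense $G_\delta$ set, no eigenfunction of $H_F$ satisfies $x \psi \in L^2(\RR)$.
\end{main_theorem}
Theorem \ref{thm:A} combines Theorem \ref{thm:pp} with Propositions \ref{prop:ladder} and \ref{prop:generic}. Its second part shows that the exceptional set cannot be removed from the first.

The next theorem says that, outside a very small set of frequencies, slow growth cannot occur.
\begin{main_theorem}
	\label{thm:B}
	Assume \eqref{eq:count} and \eqref{eq:V}. There is a set $\calZ \subset (0,\infty)$ of Hausdorff dimension zero such that every $\omega \notin \calZ$ for which \eqref{eq:sub} holds is stable.
\end{main_theorem}
For the proof see Section \ref{sec:sub}. The bound \eqref{eq:sub} is needed only at the frequency in question. Thus each known instance of it turns into a stability theorem. We record the main one.

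\begin{main_theorem}
	\label{thm:C}
	Let $\mathcal{M}$ be a flat torus or a Zoll manifold (for example a round sphere) of any dimension. Let $H_0 = 1 - \Delta$, and let $V \in C^\infty(\TT \times \mathcal{M})$ be real-valued. Then all frequencies outside a set of Hausdorff dimension zero are stable.
\end{main_theorem}
In particular, for each $\lambda \in \RR$ and almost every $\omega$, all smooth solutions of \eqref{eq:rotor} are bounded in every Sobolev space. Our last theorem concerns the harmonic oscillator, for which the gaps are constant.

\begin{main_theorem}
	\label{thm:D}
	Let $H_0 = -\Delta + |x|^2$ in $L^2(\RR^d)$. Let $V \in C^\infty(\TT \times \RR^d)$ be real-valued and bounded together with all its derivatives. Suppose that for some $\nu > 0$,
	\[
		|\partial_\theta^k V(\theta, x)| \leq C_k (1+|x|)^{-\nu}, \qquad k \geq 0.
	\]
	Then all frequencies outside a set of Hausdorff dimension zero are stable.
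\end{main_theorem}
Theorem \ref{thm:D} is proved in Section \ref{sec:osc}. We do not decide whether singular continuous spectrum appears at the exceptional parameters, nor whether one can take $\epsilon = 0$ in (b). The method does not cover quasi-periodic forcing.

To locate the spectrum of $H_F$ we use a rescaling device of \'Swiderski and Trojan \cite{ST}. They treat Jacobi matrices whose transfer matrices over a period tend to $\sigma\Id$, $\sigma = \pm 1$, so that the limit says nothing about the solutions. They show that the information sits in the deviation from $\sigma\Id$ multiplied by the unbounded coefficient, and they reach the spectral measure through truncations of the coefficient sequence.

For $H_F$, the transfer matrix of a cell comes back to $\sigma\Id$ whenever the local momentum passes a multiple of $\pi$. The rescaled deviation $R_n$ supplies the coefficients of a three-term recurrence relation. Where $R_n$ stays bounded, its limit locates the spectrum. Where $R_n$ is large, solutions are so small that $H_F$ can be truncated with a negligible error. The Floquet Hamiltonian of \eqref{eq:schr} has the same shape, with the Fourier index in place of $-x$ and $\omega$ in place of $F$. For the oscillator, the part of $R_n$ is played by the distance from resonance multiplied by a power of $n$. In Theorem \ref{thm:B}, it is \eqref{eq:sub} that justifies the truncation.

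The remaining step has no analogue in \cite{ST}. A state can spread only if an inner and an outer truncation have almost equal eigenvalues. These truncations occupy disjoint ranges of the position, so their eigenvalues move with different speeds as $F$ or $\omega$ varies. This holds regardless of the size of the perturbation, and it replaces the KAM iteration. Eliminating double resonances by moving a parameter is a familiar idea in Anderson localization, see e.g. \cite{BoG}. That slow transport can force localization was shown for random operators by Germinet and Klein \cite{GK}. Proposition \ref{prop:generic} is in the spirit of \cite{Gor, dRMS}.

Section \ref{sec:prel} collects basic facts about the two models, and Section \ref{sec:res} defines the exceptional sets. Section \ref{sec:ladder} is devoted to the ladder. In Section \ref{sec:crit} we prove a stability criterion, which is then verified in Sections \ref{sec:sub} and \ref{sec:osc}.

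\subsection*{Notation}
We put $\jp{x} = 1 + |x|$. The letters $c$ and $C$ denote positive constants that may change from line to line, and $f \lesssim g$ means $f \leq Cg$. A quantity is $O(L^{-\infty})$ if it is $O(L^{-p})$ for every $p$. A set is called \emph{thin} if it has Hausdorff dimension zero. Countable unions of thin sets are thin.

\section{Preliminaries}
\label{sec:prel}
\subsection{The ladder}
Let $I_n = (n,n+1)$. If $-\psi'' - (Fx+E)\psi = f$ on $I_n$, then interpolation between $\psi$ and $\psi''$ gives
\begin{equation}
	\label{eq:cell}
	\begin{aligned}
	\|\psi'\|_{L^2(I_n)} &\lesssim \jp{n}^{1/2} \|\psi\|_{L^2(I_n)} + \|f\|_{L^2(I_n)}, \\
	\sup_{I_n} \big(|\psi| + |\psi'|\big) &\lesssim \jp{n} \big(\|\psi\|_{L^2(I_n)} + \|f\|_{L^2(I_n)}\big),
	\end{aligned}
\end{equation}
locally uniformly in $F$ and $E$. Wronskians are continuous across \eqref{eq:jump}. By the first bound, the Wronskian of two functions from the maximal domain is integrable against $\jp{x}^{-1/2}$, so its limits at $\pm\infty$ vanish. Hence $H_F$ is self-adjoint on the maximal domain, and its eigenvalues are simple.

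By a \emph{solution} at energy $E$ we mean a real function, not identically zero, which satisfies $-\psi''-Fx\psi = E\psi$ on $\RR\setminus\ZZ$ together with \eqref{eq:jump}. The second bound in \eqref{eq:cell} shows that $\jp{x}^{-2}(H_F - i)^{-1}$ is a Hilbert--Schmidt operator. By the eigenfunction expansion theorem \cite[Chapter V]{Ber}, for spectrally almost every $E$ there is a solution with
\begin{equation}
	\label{eq:shnol}
	\jp{x}^{-2} \psi \in L^2(\RR).
\end{equation}

For $I = (a,b)$ with $a \in \ZZ \cup\{-\infty\}$ and $b \in \ZZ$, let $H_F^I$ be the operator in $L^2(I)$ defined by the form
\[
	q_I(\psi) = \int_I \big(|\psi'|^2 - Fx|\psi|^2\big) \ud x + \frac{1}{\beta} \sum_{n \in I \cap \ZZ} |\psi(n+) - \psi(n-)|^2.
\]
It obeys \eqref{eq:jump} inside $I$ and Neumann conditions at the finite endpoints. The trace inequality on each cell yields
\begin{equation}
	\label{eq:form}
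	q_I(\psi) \geq \int_I \big(\tfrac{1}{2}|\psi'|^2 - (Fx + C)|\psi|^2\big) \ud x.
\end{equation}

\subsection{The Floquet Hamiltonian}
In $L^2(\TT;\calH)$ we set
\[
	D = -i\partial_\theta, \qquad K_0 = \omega D + H_0, \qquad K = K_0 + V, \qquad \Gamma = |D| + H_0.
\]
The operator $K$ is related to \eqref{eq:schr} by Howland's formula \cite{How1},
\begin{equation}
	\label{eq:howland}
	(e^{-itK} f)(\theta) = U(\theta/\omega, \theta/\omega - t) f(\theta - \omega t).
\end{equation}
For $I \subset \RR$ we write $P_I = \ind(D \in I)$, and we abbreviate $P_{\leq L} = \ind(|D| \leq L)$ and $P_{>L} = \Id - P_{\leq L}$. For bounded $I$, the compression of $K$ to the range of $P_I$ is denoted by $K_I$. The Fourier coefficients of $V$ decay rapidly, so
\begin{equation}
	\label{eq:off}
	\|P_I V P_{I'}\| \lesssim_p \jp{\dist(I,I')}^{-p} \quad\text{for every } p.
\end{equation}

Let $W$ be one of $H_0$, $\jp{D}$, $\Gamma$. By \eqref{eq:V}, $V$ is bounded on the domain of $W^s$. Since $W$ commutes with $K_0$, the Dyson series gives
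\begin{equation}
	\label{eq:dyson}
	\|W^s e^{-itK} W^{-s}\| \leq e^{C_s|t|}.
\end{equation}
In the same way, $U(t,t')$ is bounded on $\calH^s$ for $|t-t'| \leq T$. The next lemma shows that the three weights are equivalent at bounded values of $K$.

\begin{lemma}
	\label{lem:ell}
	Let $W \in \{H_0, \jp{D}\}$. For $p \in \NN$ and $f$ in the domain of $\Gamma^p$,
	\begin{equation}
		\label{eq:ell}
		\|\Gamma^p f\| \lesssim \|K^p f\| + \|W^p f\|.
	\end{equation}
	Moreover, if $G = e^{-K^2}$, then $\Gamma^s G W^{-s}$ is bounded for every $s \geq 0$.
\end{lemma}
\begin{proof}
	In a joint eigenbasis of $D$ and $H_0$ we have $\Gamma \lesssim |K_0| + W$. Hence \eqref{eq:ell} holds with $K_0$ in place of $K$. Each term in the expansion of $K^p - K_0^p$ has at most $p-1$ factors $K_0$, thus
	\[
		\|(K^p - K_0^p) f\| \lesssim \|\Gamma^{p-1} f\| \leq \epsilon \|\Gamma^p f\| + C_\epsilon \|f\|.
	\]
	Taking $\epsilon$ small gives \eqref{eq:ell}.

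	Since $G = (4\pi)^{-1/2}\int e^{-t^2/4} e^{-itK} \ud t$, the estimate \eqref{eq:dyson} shows that $G$ is bounded on the domains of $\Gamma^p$ and $W^p$. Applying \eqref{eq:ell} to $Gf$, we get $\|\Gamma^p G f\| \lesssim \|W^p f\|$. The second assertion follows by density and interpolation.
\end{proof}

\section{Resonances between truncations}
\label{sec:res}
Let $J$ be a compact interval. An \emph{ordered pair} consists of two families $K_{\rm in}(r)$ and $K_{\rm out}(r)$, $r \in J$, of lower bounded self-adjoint operators with compact resolvent, such that for some $a \in \RR$,
\begin{equation}
	\label{eq:mono}
	K_{\rm in}(r) + ar \ \text{ is non-decreasing}, \qquad K_{\rm out}(r) + (a+1) r \ \text{ is non-increasing},
\end{equation}
in the sense of forms. Suppose that for each $N \in \NN$ we are given a collection $\calP_N$ of ordered pairs. We call $r \in J$ \emph{non-resonant} if there is $A > 0$ such that for all large $N$, all pairs in $\calP_N$ and all $E \leq N$,
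\begin{equation}
	\label{eq:nonres}
	\max\big\{ \dist\big(E, \spec K_{\rm in}(r)\big), \dist\big(E, \spec K_{\rm out}(r)\big) \big\} > N^{-A}.
\end{equation}

\begin{proposition}
	\label{prop:thin}
	Suppose that for some $B > 0$ and all large $N$ the collection $\calP_N$ has at most $N^B$ elements, and that each operator occurring in it has at most $N^B$ eigenvalues in $(-\infty, N+1]$ for every $r \in J$. Then all $r \in J$ outside a thin set are non-resonant.
\end{proposition}
\begin{proof}
	Let $\lambda_i(r)$ and $\mu_j(r)$ be the eigenvalues of $K_{\rm in}(r)$ and $K_{\rm out}(r)$, in increasing order and counted with multiplicity. By \eqref{eq:mono} and the min-max principle, the function $\lambda_i(r) - \mu_j(r) - r$ is non-decreasing. Therefore the set
	\[
		\big\{ r \in J : |\lambda_i(r) - \mu_j(r)| \leq 2N^{-A} \big\}
	\]
	has diameter at most $4N^{-A}$. If \eqref{eq:nonres} fails, then $r$ lies in such a set with $i, j \leq N^B$. So for given $N$ and $A$, the points where \eqref{eq:nonres} fails are covered by $N^{3B}$ sets of diameter at most $4N^{-A}$. The points where it fails for infinitely many $N$ thus form a set of dimension at most $(3B+1)/A$. A point which is not non-resonant belongs to this set for every $A$.
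\end{proof}

We apply this to two collections. For the ladder, $r = F$ and
\[
	\calP_N = \big\{ \big(H_F^{(-\infty,a)}, H_F^{(b,b')}\big) : a, b, b' \in \ZZ,\ 0 \leq a < b < b' \leq N \big\}.
\]
For the Floquet Hamiltonian, $r = \omega$ and
\[
	\calP_N = \big\{ \big(K_{[-a,a]}, K_{[-b,-a-1]}\big) : a, b \in \ZZ,\ 0 \leq a < b \leq N \big\}.
\]

\begin{corollary}
	\label{cor:thin}
	All fields $F > 0$, and all frequencies $\omega > 0$, outside a thin set are non-resonant.
\end{corollary}
\begin{proof}
	Let $J \subset (0,\infty)$ be compact. The parameter enters only through $-Fx$ or $\omega D$. Both $-x$ and $D$ are at least $-a$ on the inner truncation and at most $-a-1$ on the outer one. This gives \eqref{eq:mono}.

	By \eqref{eq:form} and Neumann decoupling, the operators $H_F^I$ in $\calP_N$ have $O(N^{3/2})$ eigenvalues up to $N+1$. For $K_I$ a polynomial bound follows from \eqref{eq:count} and the boundedness of $V$. Now apply Proposition \ref{prop:thin} and exhaust $(0,\infty)$ by compact intervals.
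\end{proof}

\section{The $\delta'$ Wannier--Stark ladder}
\label{sec:ladder}
\subsection{The three-term recurrence relation}
Fix $F > 0$ and $E \in \RR$. For large $n$, let $k_n = \sqrt{E + F(n+\frac{1}{2})}$, and define $\Phi_n$ by requiring that all solutions satisfy
\[
	\begin{pmatrix} \psi((n+1)-) \\ \psi'(n+1)/k_n \end{pmatrix}
	= \Phi_n
	\begin{pmatrix} \psi(n+) \\ \psi'(n)/k_n \end{pmatrix}.
\]
Then $\det \Phi_n = 1$ and
\begin{equation}
	\label{eq:Phi}
	\Phi_n =
	\begin{pmatrix} \cos k_n & \sin k_n \\ -\sin k_n & \cos k_n \end{pmatrix}
	+ O(k_n^{-2}).
\end{equation}
To see this, apply variation of constants to $-\psi'' - k_n^2\psi = F(x-n-\frac12)\psi$. The first iterate involves $k_n^{-1}$ times integrals of $x-n-\frac12$ over $I_n$ against $1$ and $e^{\pm 2ik_nx}$, so it is $O(k_n^{-2})$. The higher iterates add up to $O(k_n^{-2})$. Likewise, the transfer matrix over any part of $I_n$ is a rotation up to $O(k_n^{-1})$.

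Let $\pi m$ be the multiple of $\pi$ nearest to $k_n$, and let $\sigma = (-1)^m$. Following \cite{ST}, we introduce
\[
	R_n = k_n \big(\Phi_n - \sigma \Id\big), \qquad \rho_n = -[R_n]_{2,1} = k_n \sin k_n + O(k_n^{-1}).
\]
For a solution $\psi$ put $u_n = \psi'(n)$. The second rows of $\Phi_n$ and $\Phi_n^{-1}$ give
\begin{equation}
	\label{eq:values}
	\rho_n \psi(n+) = [\Phi_n]_{2,2} u_n - u_{n+1}, \qquad
	\rho_n \psi((n+1)-) = u_n - [\Phi_n]_{1,1} u_{n+1}.
\end{equation}
If $\rho_{n-1}\rho_n \neq 0$, the condition \eqref{eq:jump} therefore becomes
\begin{equation}
	\label{eq:rec}
	\frac{u_{n+1}}{\rho_n} + \frac{u_{n-1}}{\rho_{n-1}}
	= \bigg( \frac{[\Phi_n]_{2,2}}{\rho_n} + \frac{[\Phi_{n-1}]_{1,1}}{\rho_{n-1}} - \beta \bigg) u_n.
\end{equation}
This is an instance of the duality between point interactions and Jacobi matrices \cite{Ex2}.

For large $m$, let $x_m$ be the largest integer $n$ with $k_n \leq \pi(m+\frac12)$. Then $x_m$ is comparable to $m^2$, and $x_m - x_{m-1}$ is comparable to $m$. We set
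\[
	y_m = \|\psi\|_{L^2(x_{m-1}, x_m)}.
\]

\begin{lemma}
	\label{lem:barrier}
	There is $c > 0$ such that for all large $m$ and every solution $\psi$,
	\[
		\sup_{0 < |x - x_m| < 1} \big(|\psi(x)| + |\psi'(x)|\big) \leq e^{-cm\log m} (y_m + y_{m+1}).
	\]
\end{lemma}
\begin{proof}
	Near $x_m$ the increments $k_{n+1} - k_n$ are $O(1/m)$. Hence there is $c_0 > 0$ such that $|\rho_n| \geq m$ on the set $Z = \{n : |n - x_m| \leq c_0 m\}$, and $Z \subset (x_{m-1}, x_{m+1})$. If $n$ and $n \pm 1$ belong to $Z$, then \eqref{eq:rec} gives
	\[
		|u_n| \leq \frac{4}{|\beta| m} \max\big\{|u_{n-1}|, |u_{n+1}|\big\}.
	\]
	For $|n - x_m| \leq 1$ this can be iterated $\lfloor c_0 m\rfloor - 2$ times, so $|u_n| \leq e^{-cm\log m}\max_Z |u|$. By \eqref{eq:cell}, we have $\max_Z|u| \lesssim m^2 (y_m + y_{m+1})$. The values of $\psi$ at the endpoints of the two cells adjacent to $x_m$ are now controlled by \eqref{eq:values}. Propagating into these cells costs a factor $O(m)$, which is absorbed by decreasing $c$.
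\end{proof}

\subsection{Localization}
\begin{theorem}
	\label{thm:pp}
	If $F$ is non-resonant, then $H_F$ has pure point spectrum and its eigenfunctions satisfy \eqref{eq:decay}.
\end{theorem}
\begin{proof}
	It is enough to show that every solution $\psi$ with \eqref{eq:shnol} is square-integrable and satisfies \eqref{eq:decay}. Indeed, the spectral measure is then carried by the countable set of eigenvalues.

	On the negative half-line we use Agmon's argument. For a compactly supported Lipschitz function $\chi$, integration by parts gives $q(\chi\psi) - E\|\chi\psi\|^2 = \|\chi'\psi\|^2$, where $q = q_I$ for any $I$ containing the support of $\chi$. By \eqref{eq:form}, there is $x_0 < 0$ such that
	\[
		4\|\chi\psi\|^2 \leq \|\chi'\psi\|^2
	\]
	whenever $\chi$ is supported in $(-\infty,x_0]$. In view of \eqref{eq:shnol}, this extends to $\chi = \chi_0 \min\{e^{-x}, e^{2r+x}\}$, where $\chi_0$ is a fixed cut-off equal to $0$ on $[x_0,\infty)$ and to $1$ on $(-\infty,x_0-1]$. On the latter half-line $|\chi'| \leq \chi$, so $\|\chi\psi\|$ is bounded uniformly in $r$. Thus $e^{|x|}\psi \in L^2(-\infty,0)$. By \eqref{eq:cell}, the derivative $\psi'$ decays exponentially as well.

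	We turn to the positive half-line, where \eqref{eq:shnol} gives $y_m \lesssim m^4$. Let $\chi$ be a fixed smooth function equal to $1$ on $(-\infty,-\frac23]$ and to $0$ on $[-\frac13,\infty)$. The function $\chi(x - x_m)\psi(x)$ lies in the domain of $H_F^{(-\infty,x_m)}$, and its norm is bounded away from zero. It solves the eigenvalue equation except on $(x_m-1,x_m)$. By Lemma \ref{lem:barrier},
	\[
		\dist\big(E, \spec H_F^{(-\infty,x_m)}\big) = O(m^{-\infty}).
	\]
	We use \eqref{eq:nonres} with $a = x_{m-2}$, $b = x_{m-1}$ and $b' = N = x_m$. For large $m$ it yields
	\[
		\dist\big(E, \spec H_F^{(x_{m-1},x_m)}\big) > x_m^{-A}.
	\]
	Now apply $H_F^{(x_{m-1},x_m)} - E$ to $\chi(x_{m-1} - x)\chi(x - x_m)\psi(x)$. Lemma \ref{lem:barrier} bounds both the result and the part of $\psi$ that was cut off. Hence
	\[
		y_m \lesssim x_m^A e^{-cm\log m} (y_{m-1} + y_m + y_{m+1}).
	\]
	With a smaller $c$, this gives $y_m \leq e^{-cm\log m}(y_{m-1} + y_{m+1})$ for all large $m$. We iterate this $\lfloor m/2 \rfloor$ times and then use $y_j \lesssim j^4$. The result is $y_m \lesssim e^{-cm^2\log m}$, and \eqref{eq:decay} follows from \eqref{eq:cell}.
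\end{proof}

\subsection{Location of the spectrum}
The next proposition identifies the ladders of levels predicted in \cite{AEL, Ex1}, compare also \cite{ADE}. We need it for the density of the eigenvalues. It comes from the limit of $R_n$.

\begin{proposition}
	\label{prop:ladder}
	Suppose that there are integers $m_i \to \infty$ and $n_i$ such that
	\[
		\lim_{i \to \infty} \Big(\frac{4}{\beta} + \pi^2 m_i^2 - F\big(n_i + \tfrac12\big)\Big) = E.
	\]
	Then $E \in \spec H_F$. In particular, $\spec H_F = \RR$ if $F \notin \pi^2\QQ$.
\end{proposition}
\begin{proof}
	We may assume that $\sigma = (-1)^{m_i}$ is constant. For fixed $j \in \ZZ$ we have $k_{n_i+j}^2 - \pi^2m_i^2 \to t_j$, where $t_j = 4/\beta + Fj$. By \eqref{eq:Phi},
	\[
		\lim_{i \to \infty} R_{n_i+j} = \frac{\sigma t_j}{2} \begin{pmatrix} 0 & 1 \\ -1 & 0 \end{pmatrix}.
	\]
	Let $\psi_i$ be the solution with $\psi_i(n_i+) = v_0$ and $\psi_i'(n_i) = w_0$. It follows that $\sigma^j\psi_i((n_i+j)+) \to v_j$ and $\sigma^j\psi_i'(n_i+j) \to w_j$, where
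	\[
		w_{j+1} = w_j - \tfrac12 t_j v_j, \qquad v_{j+1} = v_j + \beta w_{j+1}.
	\]
	This system is equivalent to $v_{j+1} + v_{j-1} = -\frac12\beta F j v_j$. We choose the solution given by the Bessel functions, $v_j = J_j(-4/(\beta F))$. Then $\sum_j v_j^2 = 1$, and $v_j, w_j \to 0$ as $|j| \to \infty$.

	Fix a large $r \in \NN$, and let $f_i$ be the restriction of $\psi_i$ to $(n_i-r,n_i+r)$, extended by zero. We have $\|f_i\|^2 \to \frac12\sum_{-r \leq j < r} v_j^2$. The function $f_i$ violates \eqref{eq:jump} only at the two endpoints. If $n$ is one of them, consider
	\[
		\phi^\pm(x) = \chi^\pm(x-n) k_n^{-1}\sin\big(k_n(x-n)\big),
	\]
	where $\chi^\pm$ vanishes outside $\pm[0,\frac12]$, is smooth on that interval, and equals $1$ near $0$ and $0$ near $\pm\frac12$. The function $\phi^\pm$ vanishes at $n$ and has one-sided derivative $1$ there. Both $\phi^\pm$ and $(\phi^\pm)'' + (Fx+E)\phi^\pm$ are bounded uniformly in $i$.

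	Adding multiples of $\phi^\pm$ to $f_i$, we can make both derivatives at $n$ equal to the jump of $f_i$ divided by $\beta$. The corrected function lies in the domain of $H_F$. Letting $i \to \infty$, we obtain
	\[
		\dist(E, \spec H_F) \lesssim |v_{-r}| + |w_{-r}| + |v_{r-1}| + |w_r|,
	\]
	and the right-hand side tends to $0$ as $r \to \infty$.

	If $F \notin \pi^2\QQ$, then $\pi^2m^2$ is equidistributed modulo $F$ by Weyl's theorem. So every $E$ satisfies the hypothesis.
\end{proof}

\subsection{Exceptional fields}
\begin{proposition}
	\label{prop:generic}
	The set of $F$ for which $H_F$ has an eigenfunction with $x\psi \in L^2(\RR)$ is meagre.
\end{proposition}
\begin{proof}
	For $r \in \NN$, let $S_r$ be the set of triples $(F,E,\psi)$ such that $F \in [1/r,r]$, $|E| \leq r$, and $\psi$ is a real normalized eigenfunction of $H_F$ with eigenvalue $E$ and $\|x\psi\| \leq r$. By \eqref{eq:cell}, $S_r$ is compact in $\RR^2 \times L^2(\RR)$. Distinct eigenvalues occurring in $S_r$ with the same $F$ are at least some $\delta_r > 0$ apart. Otherwise a limit would give two orthogonal eigenfunctions with the same eigenvalue.

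	Let $I$ be a closed interval shorter than $\delta_r$. It suffices to prove that the closed set of those $F$ which occur in $S_r$ with $E \in I$ has empty interior. Suppose that it contains an interval $J$. On $J$ the eigenvalue $E(F) \in I$ is unique, hence continuous by compactness. After shrinking $J$, we can choose the sign of the eigenfunction $\psi_F$ so that it is continuous in $L^2(\RR)$.

	For $F, \tilde F \in J$, the Wronskian $\mathcal{W} = \psi_F'\psi_{\tilde F} - \psi_F\psi_{\tilde F}'$ is integrable by \eqref{eq:cell}, and its derivative
	\[
		\mathcal{W}' = \big(E(\tilde F) - E(F) + (\tilde F - F)x\big)\psi_F\psi_{\tilde F}
	\]
	is integrable too. Thus $\mathcal{W}$ vanishes at $\pm\infty$. Integrating over $\RR$ and letting $\tilde F \to F$, we find that $E'(F) = -\int x\psi_F^2 \ud x \in [-r,r]$.

	Write $\psi_F = \varrho\sin\Theta$ and $\psi_F' = \varrho\cos\Theta$ with $\varrho > 0$. We take $\Theta(x,F)$ continuous on each set $I_n \times J$, with jumps smaller than $\pi$ at the integers. This is possible because \eqref{eq:jump} preserves $\psi'$. Integrating $\mathcal{W}'$ over $(X,\infty)$ for a non-integer $X > r$, we get
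	\[
		\partial_F\Theta(X,F) = -\frac{1}{\varrho(X)^2}\int_X^\infty \big(E'(F) + x\big)\psi_F^2 \ud x < 0.
	\]
	On the other hand, by Sturm's comparison theorem, $\Theta$ increases by $k_n + O(1)$ across $I_n$. Hence for $F_1 < F_2$ in $J$,
	\[
		\Theta(X,F_2) - \Theta(X,F_1) = \tfrac23\big(\sqrt{F_2} - \sqrt{F_1}\big)X^{3/2} + O(X).
	\]
	This is positive for large $X$, a contradiction.
\end{proof}

Theorem \ref{thm:A} follows, with $\calZ$ the union of $\pi^2\QQ \cap (0,\infty)$ and the thin set from Corollary \ref{cor:thin}.

\section{A stability criterion}
\label{sec:crit}
We fix $g \in C_c^\infty((-2,2))$ with $0 \leq g \leq 1$ and $g = 1$ on $[-1,1]$, and we write
\[
	g_{E,\eta} = g\big((K-E)/\eta\big).
\]
We say that $\omega$ is \emph{confining} if for all $A \geq 1$ and $\delta > 0$,
\begin{equation}
	\label{eq:conf}
	\big\| P_{>L^{1+\delta}} \, g_{E,\eta} \, P_{\leq L} \big\| = O(L^{-\infty})
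\end{equation}
as $L \to \infty$, uniformly in $E \in [0,\omega]$ and $\eta \in [L^{-A}, L^{-1}]$. This property takes over the role of Lemma \ref{lem:barrier}.

\begin{theorem}
	\label{thm:crit}
	Assume \eqref{eq:count} and \eqref{eq:V}. If $\omega$ is non-resonant and confining, then it is stable.
\end{theorem}
\begin{proof}
	Let $A \geq 1$ be such that \eqref{eq:nonres} holds, and fix $\delta \in (0,\frac14)$. For large $L$ we set
	\[
		a = \lfloor L^{1+\delta} \rfloor, \qquad b = \lfloor L^3 \rfloor, \qquad \eta = L^{-3A-1},
	\]
	and
	\[
		P_{\rm in} = P_{\leq L}, \qquad P_{\rm out} = P_{>L^{1+2\delta}} P_{\leq L^2}.
	\]
	\begin{claim}
		\label{clm:1}
		Uniformly in $E \in [0,\omega]$,
		\[
			\min\big\{ \|g_{E,\eta}P_{\rm in}\|, \|g_{E,\eta}P_{\rm out}\| \big\} = O(L^{-\infty}).
		\]
	\end{claim}
	By \eqref{eq:nonres} with $N = b$, the point $E$ is at distance at least $5\eta$ from the spectrum of $K_{[-a,a]}$ or from that of $K_{[-b,-a-1]}$.

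	In the first case, let $S = g_{E,\eta}P_{\rm in}$ and $P = P_{\leq a}$. Then $\|(K-E)S\| \leq 2\eta\|S\|$, and $\|(\Id-P)S\| = O(L^{-\infty})$ by \eqref{eq:conf}. Since
	\[
		(K_{[-a,a]} - E)PS = P(K-E)S - PV(\Id-P)S,
	\]
	we obtain $5\eta\|PS\| \leq 2\eta\|S\| + O(L^{-\infty})$. Therefore $3\eta\|S\| = O(L^{-\infty})$, and so $\|S\| = O(L^{-\infty})$.

	In the second case, let $S = g_{E,\eta}P_{\rm out}$ and $P = P_{>a}P_{\leq b}$. We use the adjoint of \eqref{eq:conf} with $L^{1+\delta}$ in place of $L$, and \eqref{eq:conf} itself with $L^2$ in place of $L$. Together they give $\|(\Id-P)S\| = O(L^{-\infty})$. By \eqref{eq:off}, the compression $PKP$ differs by $O(L^{-\infty})$ from
	\[
		K_{[-b,-a-1]} \oplus K_{[a+1,b]}.
	\]
	The second summand is at least $\omega a - \|V\|$. So $E$ is at distance at least $5\eta$ from the spectrum of the direct sum, and the previous argument applies again. This proves the claim.

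	\begin{claim}
		\label{clm:2}
		Let $s \geq 0$ and $\epsilon > 0$. For every $n \in \ZZ$ and every bounded Borel function $\phi$ vanishing outside $[n\omega,(n+1)\omega]$,
		\[
			\big\| H_0^s \phi(K) H_0^{-s-\epsilon} \big\| \leq C_{s,\epsilon}\sup|\phi|.
		\]
	\end{claim}
	Multiplication by $e^{in\theta}$ commutes with $H_0$ and conjugates $K$ to $K + n\omega$. So we may assume that $n = 0$ and $|\phi| \leq 1$. Split $[0,\omega]$ into $O(1/\eta)$ disjoint intervals $J$ of length at most $\eta$. If $E \in J$, then
	\[
		(\phi\ind_J)(K) = g_{E,\eta} (\phi\ind_J)(K) g_{E,\eta}.
	\]
	By Claim \ref{clm:1} and summation over $J$,
	\begin{equation}
		\label{eq:inout}
		\|P_{\rm out}\phi(K)P_{\rm in}\| = O(L^{-\infty}),
	\end{equation}
	uniformly in $\phi$. We apply \eqref{eq:inout} with $L_j = 2^jL$, $j \geq 0$, in place of $L$. The intervals $(L_j^{1+2\delta}, L_j^2]$ cover $(L^{1+2\delta},\infty)$, and $P_{\leq L} = P_{\leq L_j}P_{\leq L}$. Hence
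	\[
		\big\|\jp{D}^s\phi(K)P_{\leq L}\big\| \lesssim L^{(1+2\delta)s} + \sum_{j \geq 0} L_j^{2s}\, O(L_j^{-\infty}) \lesssim L^{(1+2\delta)s}.
	\]
	Choosing $\delta$ with $2\delta s < \epsilon$ and decomposing dyadically in $|D|$, we arrive at
	\[
		\big\|\jp{D}^s\phi(K)\jp{D}^{-s-\epsilon}\big\| \lesssim 1.
	\]
	The same bound holds for $\tilde\phi(y) = e^{2y^2}\phi(y)$, and $\phi(K) = G\tilde\phi(K)G$. By Lemma \ref{lem:ell}, the operators $H_0^sG\jp{D}^{-s}$ and $\jp{D}^{s+\epsilon}GH_0^{-s-\epsilon}$ are bounded. This proves the claim.

	We now apply Claim \ref{clm:2} to the functions $e^{-ity}(y-i)^{-2}\ind_{[n\omega,(n+1)\omega)}(y)$, which are $O(\jp{n}^{-2})$. Summing over $n$, we get
	\begin{equation}
		\label{eq:unif}
		\sup_{t \in \RR}\big\|H_0^se^{-itK}f\big\| \lesssim \big\|H_0^{s+\epsilon}(K-i)^2f\big\|.
	\end{equation}
	Fix a non-zero $\chi \in C_c^\infty((0,2\pi))$. For $u \in \bigcap_s\calH^s$, let $f(\theta) = \chi(\theta)U(\theta/\omega,0)u$ on $[0,2\pi]$. Applying $K$ to $f$ replaces $\chi$ by $-i\omega\chi'$. Thus the right-hand side of \eqref{eq:unif} is at most $C\|u\|_{s+\epsilon}$. By \eqref{eq:howland}, for $j \in \ZZ$,
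	\[
		(e^{-ijTK}f)(\theta) = \chi(\theta)U(\theta/\omega,0)M^ju.
	\]
	The propagator and its inverse are bounded on $\calH^s$ over one period. Consequently $\|M^ju\|_s \lesssim \|u\|_{s+\epsilon}$ uniformly in $j$, and (b) follows.

	For $u \in \bigcap_s\calH^s$ the orbit $\{M^ju : j \in \ZZ\}$ is bounded in $\calH^1$, hence precompact in $\calH$. So $u$ lies in the closed span of the eigenvectors of $M$ (see \cite{EV}). Such $u$ are dense, thus $M$ has pure point spectrum. The projection onto the eigenspace of an eigenvalue $z$ is the strong limit of $N^{-1}\sum_{j<N}z^{-j}M^j$. By (b) it preserves $\bigcap_s\calH^s$. Smooth vectors are therefore dense in each eigenspace, and the Gram--Schmidt process gives (a).
\end{proof}

\section{Subpolynomial growth}
\label{sec:sub}
\begin{proposition}
	\label{prop:sub}
	If \eqref{eq:sub} holds at the frequency $\omega$, then $\omega$ is confining.
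\end{proposition}
\begin{proof}
	Let $p \in \NN$. By \eqref{eq:sub} and periodicity, $U(t,t')$ has norm $O(\jp{t-t'})$ on $\calH^p$. Hence \eqref{eq:howland} gives $\|H_0^pe^{-itK}H_0^{-p}\| \lesssim \jp{t}$. If $f$ is in the domain of $\Gamma^p$, then so is $e^{-itK}f$ by \eqref{eq:dyson}. Using \eqref{eq:ell} we get
	\[
		\|\Gamma^pe^{-itK}f\| \lesssim \|K^pf\| + \|H_0^pe^{-itK}f\| \lesssim \jp{t}\|\Gamma^pf\|.
	\]
	Let $E \in [0,\omega]$ and $\eta \leq 1$. We write $g_{E,\eta} = h(K)G$, where $h(y) = e^{y^2}g((y-E)/\eta)$. The Fourier transform of $h$ satisfies $\int\jp{t}|\hat h(t)| \ud t \lesssim \eta^{-1}$. Together with Lemma \ref{lem:ell}, this yields
	\[
		\big\|\jp{D}^pg_{E,\eta}\jp{D}^{-p}\big\|
		\lesssim \big\|\Gamma^ph(K)\Gamma^{-p}\big\| \cdot \big\|\Gamma^pG\jp{D}^{-p}\big\|
		\lesssim \eta^{-1}.
	\]
	The left-hand side of \eqref{eq:conf} is therefore $O(L^{A-\delta p})$, and $p$ is arbitrary.
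\end{proof}

Theorem \ref{thm:B} is now a consequence of Corollary \ref{cor:thin}, Theorem \ref{thm:crit} and Proposition \ref{prop:sub}.

\begin{proof}[Proof of Theorem \ref{thm:C}]
	Here $\calH^s = H^{2s}(\mathcal{M})$, so \eqref{eq:V} is clear, and \eqref{eq:count} follows from Weyl's law. We use the following known result. If a real potential on $\RR \times \mathcal{M}$ is smooth and bounded together with all its derivatives, then the propagator satisfies \eqref{eq:sub}. This is due to Bourgain \cite{Bou1} for the standard torus, to Berti and Maspero \cite{BM} for arbitrary flat tori, and to Delort \cite{Del} for Zoll manifolds. Negative times reduce to positive ones by complex conjugation. The result applies to $V(\omega t,x)$ for every $\omega$, so Theorem \ref{thm:B} completes the proof.
\end{proof}

\section{The harmonic oscillator}
\label{sec:osc}
In this section $H_0$ and $V$ are as in Theorem \ref{thm:D}, so that \eqref{eq:count} and \eqref{eq:V} hold. Let $w(x) = \jp{x}^{-\nu}$, and let $\Pi_\lambda$ be the projection onto the eigenspace of $H_0$ with eigenvalue $\lambda \in \{d, d+2, \ldots\}$.

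\begin{lemma}
	\label{lem:herm}
	There is $\kappa \in (0,\frac12)$ such that for $z \geq 1$ with $\dist(z, d+2\ZZ) \geq \gamma > 0$,
	\[
		\|w(H_0-z)^{-1}\| \lesssim z^{-\kappa}\gamma^{-1}.
	\]
\end{lemma}
\begin{proof}
	The normalized Hermite functions on $\RR$ satisfy $\|h_j\|_\infty \lesssim \jp{j}^{-1/12}$, see e.g. \cite{KT}. Splitting the line at $|x| = \jp{j}^{1/12}$, we get $\|\jp{x}^{-\nu}h_j\| \lesssim \jp{j}^{-\kappa}$ with $\kappa = \min\{\frac{1}{24},\frac{\nu}{12}\}$.

	Let $u = \Pi_\lambda u$, and expand $u$ in products of Hermite functions. We split it into $d$ orthogonal parts, so that in the $i$th part the $i$th index is at least $(\lambda-d)/(2d)$. This part has the form $\sum_j h_j(x_i)v_j$. The functions $v_j$ of the remaining variables are mutually orthogonal, because they are eigenfunctions of an oscillator with distinct eigenvalues. Since $w(x) \leq \jp{x_i}^{-\nu}$, we conclude that $\|w\Pi_\lambda\| \lesssim \lambda^{-\kappa}$. Finally,
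	\[
		\|w(H_0-z)^{-1}\|^2 = \|w(H_0-z)^{-2}w\|
		\leq \sum_\lambda\frac{\|w\Pi_\lambda\|^2}{(\lambda-z)^2}
		\lesssim z^{-1} + z^{-2\kappa}\gamma^{-2},
	\]
	where the two terms come from $\lambda \leq z/2$ and $\lambda > z/2$. As $\gamma \leq 1$, the lemma follows.
\end{proof}

\begin{proposition}
	\label{prop:osc}
	If $\omega$ is irrational and is not a Liouville number, then it is confining.
\end{proposition}
\begin{proof}
	There is $\tau \geq 1$ such that $\dist(n\omega,2\ZZ) \geq cn^{-\tau}$ for all $n \in \NN$. Let $L$ be large, $E \in [0,\omega]$ and $\eta \in [L^{-A},L^{-1}]$. We put
	\[
		\gamma = L^{-\kappa/2}, \qquad \ell = L^{\kappa/(4\tau)}.
	\]
	Any two integers $n$ with $\dist(E-\omega n, d+2\ZZ) < \gamma$ are at least $c\ell^2$ apart. Hence there is an integer $X \in [L,2L]$ such that none of them lies in $[-X-\ell,-X+\ell]$. By Lemma \ref{lem:herm}, for $\big||n|-X\big| \leq \ell$ we have
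	\begin{equation}
		\label{eq:res}
		\|(H_0+\omega n-E)^{-1}\| \leq \gamma^{-1}, \qquad \|w(H_0+\omega n-E)^{-1}\| \lesssim \gamma.
	\end{equation}
	For positive $n$ both bounds are trivial, since then $H_0+\omega n-E \geq cL$.

	Let $Q = \ind(|K-E| \leq 2\eta)$ and $P = P_{\leq X}$.
	\begin{claim}
		\label{clm:3}
		We have $\|[K,P]Q\| = O(L^{-\infty})$.
	\end{claim}
	Fix $p \geq 4$. For $1 \leq j \leq p$, let $P_j$ be the projection onto $\big||D|-X\big| \leq j\ell/p$, and set
	\[
		\alpha_j = \|wP_jQ\|, \qquad \xi_j = \|P_j(K_0-E)Q\|.
	\]
	By \eqref{eq:res}, we have $\|P_jQ\| \leq \gamma^{-1}\xi_j$ and $\alpha_j \lesssim \gamma\xi_j$. The operator $V/w$ is a smooth function of $\theta$ with values in the bounded operators, so it satisfies \eqref{eq:off}. Writing $K_0-E = (K-E) - (V/w)w$, we get for $j < p$,
	\[
		\xi_j \leq 2\eta\|P_jQ\| + C\alpha_{j+1} + O(L^{-\infty}).
	\]
	Since $\eta/\gamma \to 0$, the first term can be absorbed into the left-hand side. Thus $\xi_j \lesssim \alpha_{j+1} + O(L^{-\infty})$, and so
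	\[
		\alpha_j \lesssim \gamma\alpha_{j+1} + O(L^{-\infty}).
	\]
	Starting from $\alpha_p \leq 1$, we obtain $\alpha_2 \lesssim \gamma^{p-2}$, and hence $\|P_1Q\| \lesssim \gamma^{p-3}$. Finally, $[K,P] = [V,P]$, and $\|[V,P](\Id-P_1)\| = O(L^{-\infty})$ by \eqref{eq:off}. As $p$ is arbitrary, the claim follows.

	The projection $Q$ commutes with $K$, so Duhamel's formula gives $\|[P,e^{-itK}]Q\| \leq |t| \cdot \|[K,P]Q\|$. Write $\mathfrak{g} = g_{E,\eta}$, and note that $\mathfrak{g} = \mathfrak{g}Q$. By Fourier inversion and Claim \ref{clm:3},
	\[
		\|P\mathfrak{g} - \mathfrak{g}PQ\| \lesssim \eta^{-1}\|[K,P]Q\| = O(L^{-\infty}).
	\]
	Multiplying on the left by $Q$ shows that $QP\mathfrak{g} - \mathfrak{g}PQ = O(L^{-\infty})$. Taking adjoints shows that $\mathfrak{g}P - QP\mathfrak{g} = O(L^{-\infty})$. These three bounds give $\|[P,\mathfrak{g}]\| = O(L^{-\infty})$. Since $L \leq X \leq L^{1+\delta}$ for large $L$, this implies \eqref{eq:conf}.
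\end{proof}

The rational numbers and the Liouville numbers form a thin set. Hence Theorem \ref{thm:D} follows from Corollary \ref{cor:thin}, Theorem \ref{thm:crit} and Proposition \ref{prop:osc}.

\begin{thebibliography}{99}
\bibitem{ADE} J.~Asch, P.~Duclos, and P.~Exner, \emph{Stability of driven systems with growing gaps, quantum rings, and Wannier ladders}, J. Stat. Phys. \textbf{92} (1998), 1053--1070.

\bibitem{AEL} J.~E. Avron, P.~Exner, and Y.~Last, \emph{Periodic Schr\"odinger operators with large gaps and Wannier--Stark ladders}, Phys. Rev. Lett. \textbf{72} (1994), 896--899.

\bibitem{BG} D.~Bambusi and S.~Graffi, \emph{Time quasi-periodic unbounded perturbations of Schr\"odinger operators and KAM methods}, Comm. Math. Phys. \textbf{219} (2001), 465--480.

\bibitem{BGMR} D.~Bambusi, B.~Gr\'ebert, A.~Maspero, and D.~Robert, \emph{Growth of Sobolev norms for abstract linear Schr\"odinger equations}, J. Eur. Math. Soc. \textbf{23} (2021), 557--583.

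\bibitem{Bel} J.~Bellissard, \emph{Stability and instability in quantum mechanics}, Trends and developments in the eighties, World Scientific, Singapore, 1985, pp.~1--106.

\bibitem{Ber} Yu.~M. Berezanskii, \emph{Expansions in eigenfunctions of selfadjoint operators}, Amer. Math. Soc., Providence, RI, 1968.

\bibitem{BM} M.~Berti and A.~Maspero, \emph{Long time dynamics of Schr\"odinger and wave equations on flat tori}, J. Differential Equations \textbf{267} (2019), 1167--1200.

\bibitem{Bou1} J.~Bourgain, \emph{On growth of Sobolev norms in linear Schr\"odinger equations with smooth time dependent potential}, J. Anal. Math. \textbf{77} (1999), 315--348.

\bibitem{Bou2} J.~Bourgain, \emph{Growth of Sobolev norms in linear Schr\"odinger equations with quasi-periodic potential}, Comm. Math. Phys. \textbf{204} (1999), 207--247.

\bibitem{BoG} J.~Bourgain and M.~Goldstein, \emph{On nonperturbative localization with quasi-periodic potential}, Ann. of Math. \textbf{152} (2000), 835--879.

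\bibitem{Com} M.~Combescure, \emph{The quantum stability problem for time-periodic perturbations of the harmonic oscillator}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{47} (1987), 63--83.

\bibitem{dRMS} R.~del Rio, N.~Makarov, and B.~Simon, \emph{Operators with singular continuous spectrum. II. Rank one operators}, Comm. Math. Phys. \textbf{165} (1994), 59--67.

\bibitem{Del} J.-M. Delort, \emph{Growth of Sobolev norms of solutions of linear Schr\"odinger equations on some compact manifolds}, Int. Math. Res. Not. IMRN (2010), no.~12, 2305--2328.

\bibitem{DS} P.~Duclos and P.~\v{S}\v{t}ov\'{\i}\v{c}ek, \emph{Floquet Hamiltonians with pure point spectrum}, Comm. Math. Phys. \textbf{177} (1996), 327--347.

\bibitem{EK} L.~H. Eliasson and S.~B. Kuksin, \emph{On reducibility of Schr\"odinger equations with quasiperiodic in time potentials}, Comm. Math. Phys. \textbf{286} (2009), 125--135.

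\bibitem{EV} V.~Enss and K.~Veseli\'c, \emph{Bound states and propagating states for time-dependent Hamiltonians}, Ann. Inst. H. Poincar\'e Sect. A \textbf{39} (1983), 159--191.

\bibitem{Ex1} P.~Exner, \emph{The absence of the absolutely continuous spectrum for $\delta'$ Wannier--Stark ladders}, J. Math. Phys. \textbf{36} (1995), 4561--4570.

\bibitem{Ex2} P.~Exner, \emph{A duality between Schr\"odinger operators on graphs and certain Jacobi matrices}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{66} (1997), 359--371.

\bibitem{FL} R.~L. Frank and S.~Larson, \emph{On the spectrum of the Kronig--Penney model in a constant electric field}, Probab. Math. Phys. \textbf{3} (2022), 431--490.

\bibitem{GK} F.~Germinet and A.~Klein, \emph{A characterization of the Anderson metal-insulator transport transition}, Duke Math. J. \textbf{124} (2004), 309--350.

\bibitem{Gor} A.~Ya. Gordon, \emph{Pure point spectrum under 1-parameter perturbations and instability of Anderson localization}, Comm. Math. Phys. \textbf{164} (1994), 489--505.

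\bibitem{GP} B.~Gr\'ebert and E.~Paturel, \emph{On reducibility of quantum harmonic oscillator on $\RR^d$ with quasiperiodic in time potential}, Ann. Fac. Sci. Toulouse Math. \textbf{28} (2019), 977--1014.

\bibitem{GT} B.~Gr\'ebert and L.~Thomann, \emph{KAM for the quantum harmonic oscillator}, Comm. Math. Phys. \textbf{307} (2011), 383--427.

\bibitem{How1} J.~S. Howland, \emph{Stationary scattering theory for time-dependent Hamiltonians}, Math. Ann. \textbf{207} (1974), 315--335.

\bibitem{How2} J.~S. Howland, \emph{Floquet operators with singular spectrum. I, II}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{50} (1989), 309--323, 325--334.

\bibitem{KT} H.~Koch and D.~Tataru, \emph{$L^p$ eigenfunction bounds for the Hermite operator}, Duke Math. J. \textbf{128} (2005), 369--392.

\bibitem{MR} A.~Maspero and D.~Robert, \emph{On time dependent Schr\"odinger equations: global well-posedness and growth of Sobolev norms}, J. Funct. Anal. \textbf{273} (2017), 721--781.

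\bibitem{Nen} G.~Nenciu, \emph{Adiabatic theory: stability of systems with increasing gaps}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{67} (1997), 411--424.

\bibitem{ST} G.~\'Swiderski and B.~Trojan, \emph{Asymptotic behaviour of Christoffel--Darboux kernel via three-term recurrence relation II}, J. Approx. Theory \textbf{261} (2021), 105496.

\bibitem{Wang1} W.-M. Wang, \emph{Pure point spectrum of the Floquet Hamiltonian for the quantum harmonic oscillator under time quasi-periodic perturbations}, Comm. Math. Phys. \textbf{277} (2008), 459--496.

\bibitem{Wang2} W.-M. Wang, \emph{Logarithmic bounds on Sobolev norms for time dependent linear Schr\"odinger equations}, Comm. Partial Differential Equations \textbf{33} (2008), 2164--2179.
\end{thebibliography}

\end{document}
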